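\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\polylog}{polylog}

\title{The Threshold of Random $k$-SAT When Literals Are Not Events}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In random $k$-SAT every literal is one of two orthogonal states of a bit, and the satisfiability threshold is about $2^k\ln 2$. This exceeds what the Lov\'asz Local Lemma (LLL) guarantees by a factor of order $k^2$. Since the LLL needs only supermodularity, its guarantee survives when literals are non-orthogonal vectors and probability is replaced by dimension. We determine what happens to the threshold. If literals are drawn uniformly from any $t>q$ vectors in general position in $\C^q$, then as $k\to\infty$ the threshold is
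\[
(1+o(1))\,\frac{t}{t-q}\cdot\frac{q^k}{e k^2}\enspace ,
\]
that is, $t/(t-q)$ times the LLL bound. Thus one additional literal brings the threshold of random $k$-SAT down to three times the LLL bound.

For the lower bound we prove an averaged local lemma that goes beyond Shearer's criterion, and combine it with a concentration argument. For the upper bound we show that above the threshold every subspace of solutions would have large influence. Earlier upper bounds for random quantum $k$-SAT, the best of which has order $2^k/k$, are for generic constraints. Ours needs no genericity, and it implies the bound $(1+o(1))2^k/(ek^2)$ in the generic case too.
\end{abstract}

\section{Introduction}

A clause of a $k$-CNF formula forbids a $2^{-k}$ fraction of all assignments. The Lov\'asz Local Lemma~\cite{EL} shows that the formula is satisfiable if no variable occurs in more than $2^k/(ek)$ clauses. For a formula with $n$ variables and $\alpha n$ evenly spread clauses, this corresponds to density $\alpha\approx 2^k/(ek^2)$. Random formulas do far better. Achlioptas and Peres~\cite{AP} proved that they remain satisfiable up to density $2^k\ln 2-O(k)$.

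The two results rest on different things. The second uses the moments of a random variable. The first, as Achlioptas and Zampetakis~\cite{AZ} showed, uses only that the fraction of surviving assignments is a supermodular function of the set of clauses. The same is true of Shearer's criterion~\cite{She}, and hence of the local lemmata that converge to it~\cite{AZ,AKZ}. So it is natural to ask how much of the factor $k^2$ survives in a setting that has supermodularity but no underlying probability space. The standard such setting is linear algebra, with subspaces for events and relative dimension for probability.

\paragraph{Quantum Satisfiability.}
In Bravyi's quantum $k$-SAT~\cite{Bra}, a clause is a vector on $k$ of $n$ qubits. A solution is a nonzero vector of $(\C^2)^{\otimes n}$ annihilated by the projector onto every clause. Laumann, Moessner, Scardicchio, and Sondhi~\cite{LMSS} introduced random instances with generic clause vectors, and observed that generic vectors leave the fewest solutions. Ambainis, Kempe, and Sattath~\cite{AKS} proved the LLL for subspaces, and deduced satisfiability up to density $2^k/(12ek^2)$. Sattath, Morampudi, Laumann, and Moessner~\cite{SMLM} extended Shearer's criterion to subspaces. He, Li, Sun, and Zhang~\cite{HLSZ} proved it tight when the local dimension may be chosen large. For qubits, Bravyi, Moore, and Russell~\cite{BMR} bounded the generic threshold above by about $0.574\cdot 2^k$, and Ravelomanana~\cite{Rav} recently improved this to $O(2^k/k)$.

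\paragraph{Finite Alphabets.}
Generic clauses differ from classical ones in many ways at once: they are entangled, and they have continuous parameters. A smaller departure is to keep every clause a product of $k$ literals, and only enlarge the set of literals. This is the model of de Beaudrap~\cite{dB}, who analysed it for $k=2$. Another classical--quantum interpolation for $k=2$ appears in~\cite{PLS}. The lower bound of~\cite{AKS} carries over to these formulas. The upper bounds for generic clauses do not, and indeed they fail for the classical alphabet. For large $k$ we know of no earlier upper bound in this model other than the first moment bound $2^k\ln 2$.

\subsection{Our Contribution}

We find the asymptotic threshold for every alphabet in general position, in every local dimension.

Here is the heuristic, for qubits. Imposing a literal on an unconstrained qubit removes half of the dimension. Now suppose that the qubit is \emph{frozen}, i.e., that some clause forces it to satisfy a particular literal. A new literal then removes nothing if it is the same one, and everything otherwise. With $t$ literals it removes on average a fraction $1-1/t=(1+\theta)/2$, where $\theta=1-2/t$. So freezing is neutral on average when $t=2$, and harmful when $t\geq 3$. If a fraction $\phi$ of the qubits is frozen, a random clause removes about $2^{-k}e^{\theta k\phi}$ of the dimension. The clauses in turn freeze a fraction
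\[
\phi\approx \alpha k\,2^{-k}e^{\theta k \phi}
\]
of the qubits. This equation has a solution exactly when $\alpha\le 2^k/(e\theta k^2)$.

To prove satisfiability up to this point we must exceed the LLL by the factor $1/\theta$. Shearer's criterion does not help, since it agrees with the LLL to leading order on these dependency graphs, which are locally trees of large cliques. The gain comes from averaging over the literals, whereas the usual induction has to cover the worst case. We replace the induction by a maximisation, in which variables may be deleted at a price, and then show that the deletions can be dispensed with.

To prove unsatisfiability we must rule out atypical subspaces of solutions in which few variables are frozen. We express freezing by local operators, and control these operators in all states of high entropy at once.

\section{Statement of Results}

\subsection{The Threshold}

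For a unit vector $a\in\C^q$, $q\ge2$, let $P_a$ be the orthogonal projector onto its span.

\begin{definition}
An \emph{alphabet} is a set $\A$ of $t>q$ pairwise non-parallel unit vectors of $\C^q$, called \emph{letters}, such that $\frac1t\sum_{a\in \A}P_a=\frac1q I$ and only scalars commute with all the $P_a$. We write
\[
\theta=1-\frac qt \qquad\text{and}\qquad \alpha^*=\frac{q^k}{e\theta k^2}\enspace .
\]
\end{definition}

A \emph{clause} $c$ is a tuple of distinct vertices of $[n]$, together with a letter $a(c,v)$ for each of them. A subscript $v$ indicates that a $q\times q$ matrix acts on factor $v$ of $(\C^q)^{\otimes n}$. We abbreviate $P_{a(c,v),v}$ to $P_{c,v}$, and put $\Pi_c=\prod_{v\in c}P_{c,v}$. For a \emph{formula} $F$, i.e., a list of clauses, let
\[
K(F)=\bigcap_{c\in F}\ker \Pi_c \qquad\text{and}\qquad f(F)=q^{-n}\dim K(F)\enspace .
\]
The formula is \emph{satisfiable} if $f(F)>0$. For $S\subseteq[n]$, the formula $F-S$ consists of the clauses disjoint from $S$. The random formula $F_k(n,\alpha)$ has $m=\lfloor\alpha n\rfloor$ independent, uniformly random clauses of length $k$. ``With high probability'' (w.h.p.) refers to $n\to\infty$ with $k$ fixed.

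\begin{theorem}\label{thm:main}
For every alphabet and every $\eps>0$ there is $k_0$ such that the following holds for all $k\ge k_0$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha\le(1-\eps)\alpha^*$, then w.h.p.\ $F_k(n,\alpha)$ is satisfiable.
\item If $\alpha\ge(1+\eps)\alpha^*$, then w.h.p.\ $F_k(n,\alpha)$ is unsatisfiable.
\end{enumerate}
\end{theorem}

Section~\ref{sec:examples} shows that the theorem applies to any $t>q$ vectors of which every $q$ are linearly independent. In particular, it applies to any three or more distinct states of a qubit.

\subsection{An Averaged Local Lemma}

Part (i) has two ingredients. The first needs only the letters to be random.

\begin{theorem}\label{thm:lll}
For every alphabet and $\eps>0$ there is $c_0>0$ such that the following holds for all large $k$. Take any $k$-uniform hypergraph on $[n]$ with maximum degree at most $(1-\eps)q^k/(e\theta k)$, and make it a formula $F$ by choosing all letters independently and uniformly. Then w.h.p.\ $F-S$ is satisfiable for some $S$ with $|S|\le n\exp(-c_0q^k/k)$.
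\end{theorem}

The second removes the exceptional set. Call $U\subseteq[n]$ \emph{free} in $F$ if $F$ remains satisfiable when all literals on $U$ are erased from their clauses. An empty clause has $\Pi_c=I$ and cannot be satisfied. Erasing a literal strengthens a clause, so subsets of free sets are free.

\begin{theorem}\label{thm:boost}
There is an absolute constant $C$ with the following property. Let $k\ge8$, $\alpha\geq1$ and $0<\delta\le 1/(C\alpha k^3)$. Suppose that for all large $n$ the set $[\lceil\delta n\rceil]$ is free in $F_k(n,\alpha)$ with probability at least $e^{-\delta^3n}$. Then w.h.p.\ $F_k(n,\alpha)$ is satisfiable.
\end{theorem}

\subsection{Subspaces of Solutions Have Large Influence}

For an operator $X$ on $(\C^q)^{\otimes n}$, let $\D_wX=\frac1qI_w\otimes\tr_wX$. The map $\D_w$ is an orthogonal projection for the Hilbert--Schmidt norm $\|\cdot\|_2$. It is also the average of the conjugations by the $q^2$ Weyl unitaries on factor $w$. For a nonzero subspace $W$ with orthogonal projector $\Pi$, define
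\[
\Inf(W)=\frac{1}{n\dim W}\sum_{w\in[n]}\|\Pi-\D_w\Pi\|_2^2\enspace .
\]
If $W$ is spanned by a set of classical assignments, this is the probability that resampling a random coordinate of a random member takes it out of the set.

\begin{theorem}\label{thm:inf}
Fix an alphabet and $\eps>0$, let $k$ be large, and let $F=F_k(n,(1+\eps)\alpha^*)$. Then w.h.p.\ $\Inf(W)\ge k^{-0.95}$ for every $S$ with $|S|<k$ and every nonzero subspace $W\subseteq K(F-S)$.
\end{theorem}

\paragraph{Conventions.}
Implied constants depend only on the alphabet and $\eps$. We write $o(1)$ for a quantity that tends to $0$ as $k\to\infty$, for $n$ large in terms of $k$. We write $o_n(\cdot)$ and $\polylog n$ for estimates as $n\to\infty$ with $k$ fixed, and these may depend on $k$. A scalar stands for the corresponding multiple of $I$.

\section{Proof of Theorem~\ref{thm:lll}}

The first inequality below is the one behind the supermodular LLL. The second says that, on average, only a $\theta$ fraction of the dependencies of a clause count.

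\begin{lemma}\label{lem:one}
Let $F$ be any formula, and let $c$ be a clause on the vertex set $T$ with independent uniform letters. Let $T_\theta$ contain each vertex of $T$ independently with probability $\theta$. Then
\[
f(F)-f(F+c)\le q^{-|T|}f(F-T)\qquad\text{and}\qquad \E[f(F)-f(F+c)]\le q^{-|T|}\,\E f(F-T_\theta)\enspace .
\]
\end{lemma}

\begin{proof}
To \emph{pin} $v$ to $a$, erase the literal on $v$ from the clauses that have letter $a$ there, and delete the other clauses containing $v$. Call the result $F^{v,a}$. It does not involve $v$, and $P_{a,v}K(F)\subseteq K(F^{v,a})$.

Let $F^c$ be obtained by pinning every $v\in T$ to $a(c,v)$. Then $\Pi_cK(F)$ lies in the intersection of $K(F^c)$ with the range of $\Pi_c$. By rank--nullity,
\[
f(F)-f(F+c)\le q^{-|T|}f(F^c)\enspace .
\]
Since $F^c$ contains $F-T$, the first inequality follows.

Now add to $F-v$ just the clauses that have letter $a$ at $v$. They constrain only the range of $P_{a,v}$, so $f$ drops by $\frac1q(f(F-v)-f(F^{v,a}))$. Codimension is subadditive, hence
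\[
f(F-v)-f(F)\le\frac1q\sum_{a\in\A}\bigl(f(F-v)-f(F^{v,a})\bigr)\enspace .
\]
As $q/t=1-\theta$, this rearranges to
\[
\frac1t\sum_{a\in\A}f(F^{v,a})\le(1-\theta)f(F)+\theta f(F-v)\enspace .
\]
This holds for every formula, and pinnings and deletions at distinct vertices commute. Applying it at each vertex of $T$ in turn gives $\E f(F^c)\le \E f(F-T_\theta)$.
\end{proof}

Set $\lambda=1/(\theta k)$ and
\[
\Psi(F)=\max_{S\subseteq[n]}\bigl(\ln f(F-S)-\lambda|S|\bigr)\enspace .
\]
This is finite, because $S=[n]$ is allowed. Call the maximisers \emph{optimal}. Passing to such a maximiser is a relative of the density-restoring step in communication complexity~\cite{GLMWZ}. Let $\ell(S)=\sum q^{-|c|}$, where the sum is over the clauses meeting $S$.

\begin{lemma}\label{lem:opt}
Fix the vertex sets of the clauses of $F$, each of size between $k-3$ and $k$, and choose the letters independently and uniformly. For every $S$ and every $0<u\le1$,
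\[
\Pr[S\text{ is optimal}]\le\exp\Bigl(-uq^k\bigl[\lambda|S|-(e+o(1)+O(u))\,\ell(S)\bigr]\Bigr)\enspace .
\]
\end{lemma}

\begin{proof}
Consider adding a clause $c$ with random letters to an arbitrary formula $F'$. Let $S'$ be optimal for $F'$. If $c$ meets $S'$, then $\Psi$ does not change. Otherwise $\Psi$ drops by at most $-\ln(1-\kappa)$, where $f(F'-S'+c)=(1-\kappa)f(F'-S')$. By optimality, $f(F'-S'-T)\le e^{\lambda|T|}f(F'-S')$ for every $T$. Lemma~\ref{lem:one} therefore gives
\[
\kappa\le q^{-|c|}e^{\lambda k}=O(q^{-k})\qquad\text{and}\qquad \E\kappa\le q^{-|c|}(1-\theta+\theta e^\lambda)^k=(e+o(1))q^{-|c|}\enspace .
\]
So the drop $d=\Psi(F')-\Psi(F'+c)\geq 0$ satisfies
\[
\E \exp(uq^kd)\le\exp\bigl(uq^k(e+o(1)+O(u))q^{-|c|}\bigr)\enspace .
\]
Start from $F-S$ and add the clauses meeting $S$ one at a time, revealing their letters as they are added. The drops sum to $\Psi(F-S)-\Psi(F)$. If $S$ is optimal for $F$, then this sum is at least $\lambda|S|$, because $\Psi(F-S)\ge\ln f(F-S)=\Psi(F)+\lambda|S|$. Markov's inequality finishes the proof.
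\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
The degree bound gives $\ell(S)\le(1-\eps)\lambda|S|/e$. Take $u$ to be a small constant. Then $S$ is optimal with probability at most $\gamma^{2|S|}$, where $\gamma=\exp(-c_0q^k/k)$ for a suitable $c_0>0$. There are at most $(e/\gamma)^s$ sets of any size $s>\gamma n$. So w.h.p.\ every optimal set has at most $\gamma n$ elements. For an optimal set, $f(F-S)>0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:boost}}

We show that the number of vertices that can be freed is concentrated, and use this at smaller and smaller scales. Concentration of a capped survival time also underlies the proof in~\cite{OAI} of Carenini's theorem~\cite{Car} that the classical threshold exists.

Let $F=F_k(n,\alpha)$. For $1/n\le\delta\le1/4$ let $r=\lceil\delta n\rceil$. Let $\tau$ be the largest $j\le r$ such that $[j]$ is free in $F$, with $\tau=-1$ if $F$ is unsatisfiable. Let $F'$ be $F$ without one given clause $c$, and let $\tau'\ge\tau$ be the same quantity for $F'$.

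\begin{lemma}\label{lem:jump}
There is an absolute constant $C_1$ such that for $0<u\le1$,
\[
\E\bigl[e^{u\tau'}\min\{1,u^2(\tau'-\tau)^2\}\bigr]\le C_1k^3(u^2+\delta^6)\,\E e^{u\tau'}\enspace .
\]
\end{lemma}

\begin{proof}
For $0\le j\le\tau'$, let $N_j$ be the set of $v>j$ for which $[j]\cup\{v\}$ is not free in $F'$. Let $\eta_j=|N_j|/(n-j)$. Both $N_j$ and $\eta_j$ increase with $j$.

The law of $F'$ is invariant under permutations of the vertices. We may therefore regard $F'$ as given, and reveal the vertices $1,2,\ldots$ in uniformly random order. After $j<r$ steps, if $\tau'\ge j$, then $\tau'=j$ with probability $\eta_j$. Hence
\begin{equation}\label{eq:hazard}
\sum_{j=0}^{r}\E\bigl[\mathbf 1_{\tau'\ge j}\,e^{uj}\eta_j\bigr]\le\E e^{u\tau'}\enspace .
\end{equation}
Moreover, $\tau'-j$ is then dominated by a geometric variable with parameter $\eta_j$. So if $\eta_j>2u$, then conditionally on the first $j$ steps,
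\begin{equation}\label{eq:geom}
\E\bigl[e^{u(\tau'-j)}(\tau'-j+1)\bigr]\le\frac{\eta_j}{(1-(1-\eta_j)e^u)^2}\le\frac{16}{\eta_j}\enspace .
\end{equation}

Suppose that $j\le\tau'$ and that $c$ has a vertex $v\notin[j]\cup N_j$. Then $[j]$ is free in $F$: free $v$ as well, and put it in a state orthogonal to $a(c,v)$. Thus, for every $j$ with $\tau<j\le\tau'$, all vertices of $c$ outside $[r]$ lie in $N_j$. When $\tau<\tau'$, one of three cases occurs. We bound each using the independence of $c$ and $F'$.
\begin{itemize}
\item The clause $c$ has fewer than three vertices outside $[r]$. This has probability at most $k^2(2\delta)^{k-2}\le 64k^2\delta^6$.
\item It has at least three, and $\eta_{\tau+1}\le2u$. Then three vertices of $c$ lie in the largest $N_j$ with $\eta_j\le 2u$. Given $F'$, this has probability at most $k^3(2u)^3$.
\item It has at least three, and $\eta_{\tau+1}>2u$. Use $(\tau'-\tau)^2\le\sum_{j=\tau+1}^{\tau'}2(\tau'-j+1)$. The contribution of this case is at most
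\[
2u^2k^3\sum_{j=0}^r\E\bigl[\mathbf 1_{\tau'\ge j,\ \eta_j>2u}\;\eta_j^3\,e^{u\tau'}(\tau'-j+1)\bigr]\le 32u^2k^3\,\E e^{u\tau'}\enspace ,
\]
by~\eqref{eq:geom} and~\eqref{eq:hazard}.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
We use the following modified logarithmic Sobolev inequality~\cite[Theorem 6.6]{BLM}. Let $Y>0$ be a function of independent variables, and let $Y_i>0$ be a function of all but the $i$th. Then
\[
\Ent Y:=\E[Y\ln Y]-\E Y\ln\E Y\le\sum_i\E\bigl[Y\ln(Y/Y_i)-Y+Y_i\bigr]\enspace .
\]
Take the clauses as variables, with $Y=e^{u\tau}$ and $Y_i=e^{u\tau'}$. Writing $x=u(\tau'-\tau)$, the bracket on the right equals $Y_i(1-(1+x)e^{-x})\le Y_i\min\{1,x^2\}$.

Let $u\le\delta\le1/(C\alpha k^3)$, with $C$ large. The factor $C_1k^3(u^2+\delta^6)$ in Lemma~\ref{lem:jump} is then at most $1/2$. So the event $x\le1$ carries at least half of $\E e^{u\tau'}$, and $\E e^{u\tau'}\le 2e\,\E e^{u\tau}$. Altogether,
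\[
\Ent e^{u\tau}\le An(u^2+\delta^6)\,\E e^{u\tau},\qquad\text{where } A=2eC_1\alpha k^3\enspace .
\]
Let $g(u)=u^{-1}\ln\E e^{u\tau}$. Its derivative is $\Ent e^{u\tau}/(u^2\,\E e^{u\tau})$. Call $\delta$ \emph{good} if $\Pr[\tau=r]\ge e^{-\delta^3n}$. In that case $g(u_1)\ge r-\delta^3n/u_1$, and integrating the derivative gives, for $0<u_0\le u_1\le\delta$,
\begin{equation}\label{eq:herbst}
g(u_0)\ge r-\frac{\delta^3n}{u_1}-An\Bigl(u_1+\frac{\delta^6}{u_0}\Bigr)\enspace .
\end{equation}

Suppose that $\delta\ge n^{-1/5}$ is good. With $u_1=8\delta^2$ and $u_0=\delta^3$, inequality~\eqref{eq:herbst} gives $g(u_0)\ge r/2$. Hence
\[
e^{u_0r/2}\le e^{u_0r/4}+e^{u_0r}\Pr[\tau\ge r/4]\enspace .
\]
As $u_0r\ge4$ for large $n$, we get $\Pr[\tau\ge r/4]\ge e^{-u_0r}\ge e^{-2\delta^4n}\ge e^{-(\delta/4)^3n}$. So $\delta/4$ is good.

Starting from the hypothesis, we reach a good $\delta$ between $n^{-1/5}/4$ and $n^{-1/5}$. Apply~\eqref{eq:herbst} to it with $u_1=\delta^{3/2}$ and $u_0=n^{-0.9}$. This gives $g(u_0)\ge(1-o_n(1))r$, while $u_0r\to0$. If $\pi=\Pr[\tau=-1]$, then
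\[
1+(1-o_n(1))u_0r\le\E e^{u_0\tau}\le\pi+(1-\pi)e^{u_0r}=1+(1-\pi+o_n(1))u_0r\enspace .
\]
Therefore $\pi\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:inf}}

We assume that a subspace of small influence exists. We then show that in a state derived from it, the number of frozen vertices grows from one generation to the next, until it contradicts the small influence. The parameters are
\[
\varphi=k^{-0.95},\qquad h=\lceil k^{0.2}\rceil,\qquad J=\lceil\ln^2k\rceil,\qquad B=\lceil\ln^3k\rceil\enspace .
\]
Split the clauses, by their indices, into $B$ \emph{batches} of nearly equal size. For $I\subseteq[B]$, let $F_I$ consist of the batches in $I$. Split the $k$ positions in a clause into $B$ \emph{blocks} of nearly equal size. For a block $\Gamma$, let $\Gamma(c)$ be the set of vertices of $c$ in these positions.

A vertex $v$ is \emph{tame} in a formula if the clauses containing a vertex within distance $J+2$ of $v$ form a hypertree. It is then tame in every subformula. By the first moment method, w.h.p.\ all degrees in $F$ are at most $\ln n$, and at most $\ln n$ cycles have length below $10J$. We work on this event. All but $\polylog n$ vertices are then tame in $F$, and all balls of radius $O(J)$ have $\polylog n$ vertices.

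\subsection{Operators That Detect Frozen Vertices}

For letters $a\ne b$, let $Q_{ab}$ be the orthogonal projector onto the span of $(1-P_a)b$. Let $Q_{aa}=0$, and
\[
R_a=\frac1t\sum_{b\in\A}Q_{ab}-\frac1q(1-P_a)\enspace .
\]
Since $(1-P_a)P_b(1-P_a)\le Q_{ab}\le 1-P_a$, we have
\begin{equation}\label{eq:R}
0\le R_a\le1-P_a\qquad\text{and}\qquad\tr R_a=\frac{t-1}t-\frac{q-1}q=\frac\theta q\enspace .
\end{equation}

For each $I$ with $|I|\geq B-J$ and each vertex $v$, we define mutually orthogonal projectors $\Phi^I_{v,a}$, $a\in\A$, to be read as ``$v$ is forced to be orthogonal to $a$''. They will not act on $v$, and will act only within distance $j(I)=|I|-(B-J)$ of $v$ in $F_I$. Given these, put
\[
\Phi^I_v=\sum_a\Phi^I_{v,a}\qquad\text{and}\qquad E^I_{b,v}=(1-\Phi^I_v)P_{b,v}+\sum_a\Phi^I_{v,a}Q_{ab,v}\enspace .
\]
The projector $E^I_{b,v}$ is to be read as ``$v$ cannot satisfy the literal $b$''. As before, $E^I_{c,v}$ and $R_{c,v}$ refer to the letter $a(c,v)$.

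If $j(I)=0$, or if $v$ is not tame in $F_I$, let $\Phi^I_{v,a}=0$. Otherwise consider a clause $c\ni v$ in batch $i\in I$, and let $\Gamma$ be the block with $v\in\Gamma(c)$. Set
\[
\Lambda_{c,v}=\prod_{z\in\Gamma(c)\setminus\{v\}}P_{c,z}\prod_{z\in c\setminus\Gamma(c)}E^{I\setminus\{i\}}_{c,z},\qquad
H_{c,v}=\prod_{c'}(1-\Lambda_{c',v}),\qquad
\Phi^I_{v,a}=\sum_{c:\,a(c,v)=a}\Lambda_{c,v}H_{c,v}\enspace .
\]
Here $c'$ runs over the clauses of $F_I$ that contain $v$ and precede $c$, and the dependence of $\Lambda$ and $H$ on $I$ is suppressed. By tameness, the factors of $\Lambda_{c,v}$ have disjoint supports, and so do the $\Lambda_{c,v}$ for different $c\ni v$. So all of these operators are projectors with the stated properties.

The next lemma is an operator form of the induction of constraints in~\cite{Bra,dB}.

\begin{lemma}\label{lem:frozen}
If $\psi$ satisfies all clauses within distance $j(I)$ of $v$, then $P_{a,v}\Phi^I_{v,a}\psi=0$ for every letter $a$.
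\end{lemma}

\begin{proof}
We use induction on $j(I)$. Let $c,i,\Gamma$ be as above, let $I'=I\setminus\{i\}$ and $z\in c\setminus\Gamma(c)$, and write $b=a(c,z)$. For each letter $a$ there is a matrix $V_{ab}$ with $Q_{ab}=V_{ab}P_b(1-P_a)$. By induction, $1-P_{a,z}$ fixes $\Phi^{I'}_{z,a}\psi$. Therefore
\[
E^{I'}_{c,z}\psi=V_zP_{c,z}\psi,\qquad\text{where } V_z=1-\Phi^{I'}_z+\sum_a\Phi^{I'}_{z,a}V_{ab,z}\enspace .
\]
The supports for different $z$ are disjoint. So $P_{c,v}\Lambda_{c,v}\psi=(\prod_zV_z)\Pi_c\psi=0$.
\end{proof}

Averaging $E^I_{b,v}$ over all vertices $v$ and letters $b$ gives $\frac1q+Y^I$, where
\[
Y^I=\frac1n\sum_{v,a}\Phi^I_{v,a}\Bigl(R_{a,v}-\frac1qP_{a,v}\Bigr)\enspace .
\]

\subsection{A State in Which the Averages Are Concentrated}

For an operator $X$ with $\|X\|_2=1$, write $\av{O}=\tr(X^*OX)$. Let $\mathsf S$ denote von Neumann entropy.

\begin{lemma}\label{lem:state}
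Suppose that $|S|<k$, that $0\ne W\subseteq K(F-S)$, and that $\Inf(W)<\varphi$. Then there is $X$ with $\|X\|_2=1$ such that, for all $I$:
\begin{enumerate}[label=(\alph*)]
\item $\mathsf S(XX^*)\ge n\ln q-O(\varphi n\ln k)$.
\item $\|(Y^I-\av{Y^I})X\|_2=o_n(1)$.
\item $\sum_{v,a}\av{P_{a,v}\Phi^I_{v,a}}=o_n(n)$ and $\sum_v\av{\Phi^I_v}=O(\varphi n)$.
\item If $\D_wM_w=0$ and $\|M_w\|\le1$ for every $w$, then $\sum_w|\av{M_w}|=O(\sqrt\varphi\,n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the projector onto $W$, and let $d=\dim W$. We first bound $d$ from below. The operator $\D_w\Pi$ has at most $q^2d$ nonzero eigenvalues $b\in(0,1]$. They sum to $d$, and $\sum b(1-b)=\|\Pi-\D_w\Pi\|_2^2$. Separating the eigenvalues below $k^{-2}$ from the rest,
\[
\mathsf S(\D_w\Pi/d)-\mathsf S(\Pi/d)=\frac1d\sum b\ln\frac1b=O(\ln k)\Bigl(\frac{\|\Pi-\D_w\Pi\|_2^2}d+\frac1{k^2}\Bigr)\enspace .
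\]
The left side is $\ln q$ minus the entropy of $w$ conditional on all other vertices. By strong subadditivity~\cite{LR}, these conditional entropies sum to at most $\ln d$. Hence $\ln d\ge n\ln q-O(\varphi n\ln k)$.

Next we measure all the $Y^I$ weakly. Fix a smooth real function $\chi$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\chi(x-j)^2=1$, and let $\sigma=1/\ln n$. For $z=(z_I)$ with entries in $\sigma\mathbb Z$, let
\[
X_z=\prod_I\chi\Bigl(\frac{Y^I-z_I}\sigma\Bigr)\cdot\Pi\enspace ,
\]
with the factors in a fixed order. Only $\polylog n$ of the $X_z$ are nonzero, and $\sum_z\|X_z\|_2^2=d$.

Each $Y^I$ is an average of $n$ operators of norm at most $1$. Each of these acts on $\polylog n$ vertices, and each vertex is acted on by $\polylog n$ of them. Let $O$ be another $Y^{I'}$, or an operator of norm at most $1$ on $\polylog n$ vertices. Then $\|[Y^I,O]\|\le(\polylog n)/n$. The same bound holds for the factors of $X_z$ in place of $Y^I$, because Fourier inversion gives $\|[\chi(M),O]\|\le C_\chi\|[M,O]\|$ for Hermitian $M$. So such operators $O$, and the maps $\D_w$, can be moved through the factors with negligible error. This gives
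\begin{gather*}
\sum_z\sum_w\|X_z-\D_wX_z\|_2^2\le(\varphi+o_n(1))nd,\qquad \sum_z\|(Y^I-z_I)X_z\|_2^2=o_n(1)\,d,\\
\sum_z\sum_{v,a}\|P_{a,v}\Phi^I_{v,a}X_z\|_2^2=o_n(n)\,d\enspace .
\end{gather*}
The last estimate uses Lemma~\ref{lem:frozen}, which applies to all but the $\polylog n$ vertices near $S$.

Pick $z$ with probability $\|X_z\|_2^2/d$. By Markov's inequality there is a $z$ with $\|X_z\|_2^2\ge d/n$ for which $X=X_z/\|X_z\|_2$ satisfies (b), the first part of (c), and
\begin{equation}\label{eq:smooth}
\sum_w\|X-\D_wX\|_2^2=O(\varphi n)\enspace .
\end{equation}
Since $\|X_z\|\le1$, we have $\|XX^*\|\le n/d$, which gives (a).

Neither $\Phi^I_{v,a}$ nor $\D_vX$ acts on $v$, so $\|\Phi^I_{v,a}\D_vX\|_2=\sqrt q\,\|P_{a,v}\Phi^I_{v,a}\D_vX\|_2$. Consequently
\[
\|\Phi^I_{v,a}X\|_2\le\sqrt q\,\|P_{a,v}\Phi^I_{v,a}X\|_2+(1+\sqrt q)\|X-\D_vX\|_2\enspace ,
\]
and the second part of (c) follows from~\eqref{eq:smooth}. Finally, $\D_wM_w=0$ implies $\tr((\D_wX)^*M_w\D_wX)=0$. So $|\av{M_w}|\le2\|X-\D_wX\|_2$, and (d) follows by Cauchy--Schwarz.
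\end{proof}

States of such high entropy cannot distort a random sum by much.

\begin{lemma}\label{lem:mart}
Let $Z_1,\ldots,Z_M$ be an adapted sequence of operators on $(\C^q)^{\otimes n}$ with $0\le Z_s\le1$. Let $\E_{s-1}$ denote conditional expectation given the past, and let $u\in\mathbb R$. With probability at least $1-n^{-2}$, every $X$ with $\|X\|_2=1$ satisfies
\[
u\sum_s\av{Z_s}-(e^u-1)\sum_s\av{\E_{s-1}Z_s}\le n\ln q-\mathsf S(XX^*)+2\ln n\enspace .
\]
\end{lemma}

\begin{proof}
Tropp~\cite{Tro} deduced from Lieb's concavity theorem that $\E\tr e^{H+Z}\le\tr e^{H+\ln\E e^Z}$, for a fixed Hermitian $H$ and a random Hermitian $Z$. We also have $\ln\E_{s-1}e^{uZ_s}\le(e^u-1)\E_{s-1}Z_s$. Hence $H=\sum_s(uZ_s-(e^u-1)\E_{s-1}Z_s)$ satisfies $\E\tr e^H\le q^n$. Now use Markov's inequality and the Gibbs variational principle $\av H\le\ln\tr e^H-\mathsf S(XX^*)$.
\end{proof}

\subsection{From One Generation to the Next}

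\begin{lemma}\label{lem:step}
W.h.p.\ the following holds for every $X$ with properties (a)--(d), every $I$ with $j(I)\ge1$, every $i\in I$, and every block $\Gamma$. Let $g=|\Gamma|$ and $\beta=(1+q\av{Y^{I\setminus\{i\}}})^{k-g}$. Then
\[
\sum_c\sum_{v\in\Gamma(c)}\av{R_{c,v}\Lambda_{c,v}H_{c,v}}\ge(\theta-o(1))\,\frac mB\,g\,q^{-k-1}\min\{\beta,k^{0.1}\}\enspace ,
\]
where $c$ runs over the clauses of batch $i$ whose vertices are all tame in $F$.
\end{lemma}

The left side counts clauses with one true literal, and there are too few of those for Lemma~\ref{lem:mart} to be useful. So we count clauses with two true literals, which are about $g$ times as numerous. We then use (d) to turn one of the two literals false.

\begin{proof}
Let $I'=I\setminus\{i\}$ and condition on $F_{I'}$. Reveal the clauses $c_1,c_2,\ldots$ of batch $i$ in order. Call $c_s$ \emph{active} if its vertices are tame in $F_{I'}+c_1+\dots+c_s$. For active $c=c_s$ and distinct $v,w\in\Gamma(c)$, define the projectors
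\[
C_{s,v,w}=\prod_{z\in\Gamma(c)\setminus\{v,w\}}P_{c,z}\prod_{z\in c\setminus\Gamma(c)}E^{I'}_{c,z}\qquad\text{and}\qquad G_{s,w}=\sum_{v\in\Gamma(c)\setminus\{w\}}(1-P_{c,v})C_{s,v,w}\enspace .
\]
In all other cases let $G_{s,w}=0$. Let $U_{s,w}$ be the spectral projector of $\sum_{r<s}G_{r,w}$ for the eigenvalues below $h$. It stops us from using one vertex too often, and it does not act on $w$. For active $c=c_s$ put
\[
T_{s,v,w}=U_{s,v}U_{s,w}R_{c,v}C_{s,v,w},\qquad Z_s=\sum_{v\ne w}T_{s,v,w}(1-P_{c,w}),\qquad Z'_s=\frac1k\sum_wG_{s,w}\enspace ,
\]
and otherwise let $Z_s=Z_s'=0$. The factors of $T_{s,v,w}$ have disjoint supports. By~\eqref{eq:R}, the terms of $Z_s$ for different unordered pairs $\{v,w\}$ have orthogonal ranges. So $0\le Z_s\le2$, and clearly $0\le Z'_s\le1$.

Apply Lemma~\ref{lem:mart} to $Z_s/2$ with $u=-1/\ln k$, and to $Z_s'$ with $u=1$. Take a union bound over $I,i,\Gamma$ and the length $M$ of an initial segment of the batch. This shows that w.h.p., for all of these choices and all $X$ satisfying (a),
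\begin{equation}\label{eq:conc}
\sum_{s\le M}\av{Z_s}\ge(1-o(1))\sum_{s\le M}\av{\E_{s-1}Z_s}-\Delta,\qquad \sum_{s\le M}\av{Z'_s}\le2\sum_{s\le M}\av{\E_{s-1}Z'_s}+\Delta\enspace ,
\end{equation}
where $\Delta=O(\varphi n\ln^2k)$. The rest of the proof is deterministic. Choose
\[
M=\Bigl\lfloor\frac mB\min\Bigl\{1,\frac{k^{0.1}}\beta\Bigr\}\Bigr\rfloor,\qquad \nu=g(g-1)(q-1)q^{1-k},\qquad\mu=\frac{M\nu\beta}n\enspace .
\]
By (c), $\beta\ge1-o_n(1)$. So $\Omega(B^{-3})\le\mu\le O(k^{0.1})$. Each of $\Delta$, $h\varphi n$ and $h\sqrt\varphi\,n$ is therefore $o(1)\mu n$. All sums over $s$ below are over $s\le M$.

\smallskip\noindent\emph{Step 1: counting clauses with two true literals.}
Given the past, $k$ independent uniform vertices are distinct and form an active clause with probability $1-o_n(1)$. For independent vertices and letters, the expectation of an ordered product is the product of the expectations. So, in operator norm,
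\[
\E_{s-1}Z_s=\nu\,\bar R_s\bar U_s(1+qY^{I'})^{k-g}+o_n(1),\qquad\E_{s-1}Z'_s=\frac\nu k(1+qY^{I'})^{k-g}+o_n(1)\enspace ,
\]
where $\bar U_s=\frac1n\sum_wU_{s,w}$ and $\bar R_s=\frac1{nt}\sum_{v,a}U_{s,v}R_{a,v}$. By (b), the last factor can be replaced by $\beta$ inside $\av\cdot$, with error $o_n(1)$.

Since $1-U_{s,w}\le h^{-1}\sum_{r\le M}G_{r,w}$, the second part of~\eqref{eq:conc} gives
\[
\av{1-\bar U_s}\le\frac k{hn}\sum_{r\le M}\av{Z'_r}\le\frac{2\mu+k\Delta/n+o_n(1)}h=o(1)\enspace .
\]
In particular $\|(1-\bar U_s)X\|_2=o(1)$. By~\eqref{eq:R} and (d), the average of $\av{R_{a,v}}$ is $\theta/q^2+o(1)$. It differs from $\av{\bar R_s}$ by at most $\av{1-\bar U_s}$. Hence $\av{\bar R_s\bar U_s}=\theta/q^2+o(1)$, and the first part of~\eqref{eq:conc} gives
\begin{equation}\label{eq:two}
\sum_s\av{Z_s}\ge\Bigl(\frac\theta{q^2}-o(1)\Bigr)\mu n\enspace .
\end{equation}
From now on we omit from this sum the $\polylog n$ clauses having a vertex that is not tame in $F$.

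\smallskip\noindent\emph{Step 2: counting each frozen vertex once.}
Let $v$ be tame in $F$. All the projectors $G_{r,v}$ and $\Lambda_{c',v}$ commute with one another. Indeed, those of different clauses have disjoint supports. If $G_{r,v}\ne0$, then $v\in\Gamma(c_r)$, so $G_{r,v}$ and $\Lambda_{c_r,v}$ are polynomials in the same commuting projectors. In a common eigenbasis we see that
\begin{equation}\label{eq:cap}
\sum_sU_{s,v}G_{s,v}\le h\qquad\text{and}\qquad1-H_{c_s,v}\le\Phi^I_v\enspace .
\end{equation}
It also follows that $H_{c_s,v}$ commutes with $U_{s,v}$. Its support is disjoint from $w$ and from those of the other factors of $T_{s,v,w}$. Hence
\[
\sum_s\sum_wT_{s,v,w}(1-P_{c_s,w})(1-H_{c_s,v})\le\sum_sU_{s,v}G_{s,v}\Phi^I_v\le h\Phi^I_v\enspace .
\]
Put $A_{s,w}=\sum_vT_{s,v,w}H_{c_s,v}$. Summing over $v$ and using (c),
\begin{equation}\label{eq:once}
\sum_{s,w}\av{A_{s,w}(1-P_{c_s,w})}\ge\sum_s\av{Z_s}-O(h\varphi n)\enspace .
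\end{equation}

\smallskip\noindent\emph{Step 3: turning one literal false.}
The operator $A_{s,w}$ does not act on $w$, and $0\le A_{s,w}\le U_{s,w}G_{s,w}$. So $M_w=\sum_sA_{s,w}(1-qP_{c_s,w})$ has $\D_wM_w=0$, and $\|M_w\|\le qh$ by~\eqref{eq:cap}. Writing $1-P=(q-1)P+(1-qP)$ and using (d),
\begin{equation}\label{eq:flip}
\sum_{s,w}\av{A_{s,w}(1-P_{c_s,w})}\le(q-1)\sum_{s,w}\av{A_{s,w}P_{c_s,w}}+O(h\sqrt\varphi\,n)\enspace .
\end{equation}
Finally, $C_{s,v,w}P_{c_s,w}=\Lambda_{c_s,v}$ for each of the $g-1$ choices of $w$. Dropping the commuting projectors $U_{s,v}$ and $U_{s,w}$,
\[
\sum_wA_{s,w}P_{c_s,w}\le(g-1)\sum_{v\in\Gamma(c_s)}R_{c_s,v}\Lambda_{c_s,v}H_{c_s,v}\enspace .
\]
Together with~\eqref{eq:two}, \eqref{eq:once} and~\eqref{eq:flip}, this shows that the sum in the lemma is at least
\[
\frac{(\theta/q^2-o(1))\mu n}{(q-1)(g-1)}=(\theta-o(1))\,Mg\,q^{-k-1}\beta\enspace .\qedhere
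\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Suppose that some $W$ has $\Inf(W)<\varphi$. Take $X$ from Lemma~\ref{lem:state}, and set $y_I=kq\av{Y^I}$. By (c),
\begin{equation}\label{eq:y}
y_I=\frac{kq}n\sum_{v,a}\av{\Phi^I_{v,a}R_{a,v}}-o_n(1)=O(k\varphi)=O(k^{0.05})\enspace .
\end{equation}
Let $y_j$ be the minimum of $y_I$ over the sets with $j(I)=j$, so that $y_0=0$. Let $j(I)=j+1$. In Lemma~\ref{lem:step} we then have $\beta\ge(1-o(1))\exp((1-2/B)y_j)$, by~\eqref{eq:y} and $g\le2k/B$. Sum the lemma over all blocks and over the $|I|=(1-o(1))B$ batches. Since $\theta k^2q^{-k}m/n\to(1+\eps)/e$, we get
\[
y_{j+1}\ge\frac{1+\eps-o(1)}e\,\min\bigl\{e^{(1-2/B)y_j},\,k^{0.1}\bigr\}\enspace .
\]
This is the heuristic recursion from the introduction; a classical counterpart is the hypergraph collapse of Darling and Norris~\cite{DN}. It gives $y_1\ge1/3$. As $e^y\ge ey$, it also gives $y_{j+1}\ge\min\{(1+\eps/2)y_j,\,k^{0.1}/3\}$. Hence $y_J\ge k^{0.1}/3$, contradicting~\eqref{eq:y}.
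\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By monotonicity, and after renaming $\eps$, it suffices to treat $\alpha=(1\mp2\eps)\alpha^*$ with $\eps$ small.

\begin{proof}[Proof of (i)]
Let $\alpha=(1-2\eps)\alpha^*$, $\delta=q^{-2k}$ and $U=[\lceil\delta n\rceil]$. For large $k$ we have $\delta\le1/(C\alpha k^3)$. So by Theorem~\ref{thm:boost} it suffices to show that $U$ is free with probability at least $e^{-\delta^3n}$.

Call a clause \emph{admissible} if it has at most three vertices in $U$. Draw $m^+=\lfloor(1-\eps)\alpha^*n\rfloor$ independent uniform admissible clauses and erase their literals on $U$. Call the resulting formula $F^+$.

Fix $S\subseteq[n]\setminus U$. An admissible clause meets $S$ with probability at most $(1+o(1))k|S|/n$. It meets both $S$ and $U$ with probability $o(1)k|S|/n$. So, for bounded $x>0$,
\[
\E\exp\bigl(xq^k\ell(S)\bigr)\le\exp\Bigl(\frac{m^+k|S|}n(e^x-1+o(1))\Bigr),\qquad\text{where }\frac{m^+k}n\le\frac{(1-\eps)\lambda q^k}e\enspace .
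\]
Insert this in Lemma~\ref{lem:opt}, with $u$ a small constant and $x=u(e+o(1)+O(u))$. We find that $S$ is optimal for $F^+$ with probability at most
\[
\exp\bigl(-\lambda q^k|S|\,(\eps u-O(u^2)-o(1))\bigr)\le\gamma^{2|S|},\qquad\text{where }\gamma=\exp(-\Omega(q^k/k))\enspace .
\]
As in the proof of Theorem~\ref{thm:lll}, w.h.p.\ $F^+-S$ is satisfiable for some $S\subseteq[n]\setminus U$ with $|S|\le\gamma n$. By the pigeonhole principle, one fixed such $S$ works with probability at least $2e^{-\sqrt\gamma n}$.

By the Chernoff bound, fewer than $m$ clauses of $F^+$ avoid this $S$ with probability at most $e^{-n}$. Given their number, the clauses that avoid $S$ are independent and uniform among such admissible clauses. So $U$ is free, with probability at least $e^{-\sqrt\gamma n}$, in a formula of $m$ independent uniform admissible clauses avoiding $S$. This is the law of $F_k(n,\alpha)$ conditioned on all its clauses being admissible and avoiding $S$. Therefore
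\[
\Pr[U\text{ is free in }F_k(n,\alpha)]\ge(1-k^4\delta^4-k\gamma)^m\,e^{-\sqrt\gamma n}\ge e^{-\delta^3n}\enspace ,
\]
because $\alpha k^4\delta=o(1)$ and $\gamma$ is doubly exponentially small in $k$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\alpha=(1+2\eps)\alpha^*$. Let $F$ consist of the first $\lfloor(1+\eps)\alpha^*n\rfloor$ clauses, and assume that it satisfies the conclusion of Theorem~\ref{thm:inf}. As in~\cite{BMR,Rav}, we follow the decay of the dimension as further clauses are added.

Let $W$ be a nonzero subspace with projector $\Pi$, and let $P$ be any orthogonal projector. The eigenvalues of $\Pi P\Pi$ lie in $[0,1]$, so
\[
\dim PW\ge\tr\bigl(2\Pi P\Pi-(\Pi P\Pi)^2\bigr)=\tr P\Pi+\tfrac12\|[P,\Pi]\|_2^2\enspace .
\]
The quadratic form $\frac1{2t}\sum_a\|[P_a,M]\|_2^2$ on $q\times q$ matrices vanishes only on scalars. So it is at least $c_1\|M-\frac1q\tr M\|_2^2$, for some $c_1>0$ depending on the alphabet. This inequality persists after tensoring with the other factors. Hence, for a uniform vertex $v$ and a uniform letter $a$,
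\begin{equation}\label{eq:gain}
\E\dim P_{a,v}W\ge\Bigl(\frac1q+c_1\Inf(W)\Bigr)\dim W\enspace .
\end{equation}

Now let $W_0\subseteq K(F)$, and let $c$ be a fresh clause on $v_1,\ldots,v_k$. Put $W_j=P_{c,v_j}W_{j-1}$. Then $W_j\subseteq K(F-\{v_1,\ldots,v_j\})$. So Theorem~\ref{thm:inf} and~\eqref{eq:gain} apply at every step, with an error $O(k/n)\dim W_{j-1}$ due to the vertices already used. For large $k$ this gives
\[
\E\dim\Pi_cW_0=\E\dim W_k\ge\Bigl(\frac1q+\frac{c_1}2k^{-0.95}\Bigr)^k\dim W_0\ge k^3q^{-k}\dim W_0\enspace .
\]
By rank--nullity, each remaining clause multiplies the expected dimension of the solution space by at most $1-k^3q^{-k}$. At least $\eps\alpha^*n-1$ clauses remain. So the expected final dimension is at most $q^ne^{-\Omega(kn)}$, which tends to $0$.
\end{proof}

\section{Thresholds for Specific Alphabets}\label{sec:examples}

Take any $t>q$ vectors in $\C^q$ of which every $q$ are linearly independent. Replacing each vector $a$ by $Ma$, with $M$ invertible, does not change the dimension of any solution space. A suitable $M$ turns the vectors into an alphabet, by the complex form of Forster's theorem~\cite{For}, whose short proof we recall.

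Consider $\prod_a\|Ma\|$ on $\mathrm{SL}_q(\C)$. By Hadamard's inequality, the product of the $q$ smallest factors is bounded away from zero, and hence so is each other factor. The largest factor is at least a constant times $\|M\|$. So the product attains its minimum. At the minimum, differentiation shows that the projectors onto the vectors $Ma$ sum to a scalar. If a non-scalar matrix commuted with all of them, the vectors would be split between two complementary proper subspaces. This would force $t\le q$.

Table~\ref{tab} lists some cases. The constant depends only on $t$ and $q$, and not on the angles between the letters.

\begin{table}[ht]
\centering
\begin{tabular}{l|ccc}
Literals & $q$ & $t$ & Threshold as $k\to\infty$\\
\hline
$|0\rangle,|1\rangle$ (classical $k$-SAT~\cite{AP}) & 2 & 2 & $2^k\ln2$\\
$|0\rangle,|1\rangle$ and any third state & 2 & 3 & $3\cdot2^k/(ek^2)$\\
$|0\rangle,|1\rangle,|+\rangle,|-\rangle$ & 2 & 4 & $2\cdot2^k/(ek^2)$\\
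The six Pauli eigenstates & 2 & 6 & $\frac32\cdot2^k/(ek^2)$\\
The vertices of a regular simplex & $q$ & $q+1$ & $(q+1)\,q^k/(ek^2)$
\end{tabular}
\caption{Satisfiability thresholds, up to a factor $1+o(1)$.}\label{tab}
\end{table}

On any hypergraph, generic clause vectors minimise the dimension of the solution space~\cite{LMSS}. So Theorem~\ref{thm:main}(ii), with $q=2$ and $t$ large, also bounds the threshold of generic random quantum $k$-SAT by $(1+o(1))2^k/(ek^2)$. This improves the bound of~\cite{Rav} by a factor of order $k$, and matches the order of the lower bound in~\cite{AKS}. All of our thresholds are asymptotic in $k$; we do not determine the threshold for any particular $k$.

\end{document}
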